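\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\wt}{\widetilde}
\newcommand{\ve}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Holomorphy of exterior cube $L$ functions for $GL_7$ and $GL_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Fix a number field $F$ with adele ring $\A$, and let $n$ be $7$ or $8$. Let $\pi$ be a unitary cuspidal representation of $GL_n(\A)$, with Satake parameters $t_v$ outside a finite set of places $S$, and let $\chi$ be a unitary Hecke character. The exterior cube gives an Euler product
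$$
L^S(s,\pi,\wedge^3\otimes\chi)=\prod_{v\notin S}\det\big(1-\chi_v(\varpi_v)\,q_v^{-s}\wedge^3t_v\big)^{-1}
$$
of degree $35$ or $56$. Langlands \cite{La} found it in the constant term of an Eisenstein series on $E_n$ and deduced its meromorphic continuation. Shahidi \cite{Sh1} supplied the remaining local factors and proved that the completed function satisfies
\begin{equation}\label{eq: FE}
L(s,\pi,\wedge^3\otimes\chi)=\ve(s,\pi,\wedge^3\otimes\chi)\,L(1-s,\wt\pi,\wedge^3\otimes\chi^{-1}).
\end{equation}
Functoriality predicts that all of its poles lie on the lines $\Re(s)=0$ and $\Re(s)=1$.

For $GL_m$ with $m\le5$ the exterior cube is a twist of a lower exterior power of the dual. For $GL_6$ one has the integral representation of Ginzburg and Rallis \cite{GR}. No such integral is known for $GL_7$ or $GL_8$, so one must work with the Eisenstein series. The method for this is due to Kim and to Kim and Shahidi \cite{K1,K2,KS1,KS2}. A pole of the $L$ function produces a residual representation. This forces a twist of $\pi$ to be self-dual, which disposes of all other $\pi$. In the self-dual case one tries to show that some local component of the residue is not unitary.

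That last step works at a suitable place where $\pi$ is tempered or nearly so. In low rank such places exist \cite{Ra,K3}, but a cuspidal representation of $GL_7$ or $GL_8$ is not known to have any. For $n=7$, the spin lifting of Chenevier and Gan \cite{CG} allows one to write the partial $L$ function as a twisted symmetric square $L$ function divided by a Hecke $L$ function. This leaves the zeros of the denominator as possible poles. To our knowledge, poles inside the critical strip have not been excluded for general self-dual $\pi$ for either value of $n$.

Theorem \ref{thm: main} is the main result of this paper. It says that \emph{for every self-dual cuspidal $\pi$ on $GL_7$ or $GL_8$, over every number field, the completed function $L(s,\pi,\wedge^3)$ is holomorphic apart from at most simple poles at $0$, $\frac12$ and $1$.} No hypothesis towards the Ramanujan conjecture is made.

The point $\frac12$ is not settled completely. We remove it for all $\pi$ of symplectic type. For $\pi$ of orthogonal type we remove it whenever Shahidi's local root numbers agree with the Artin root numbers, for example when the conductor is squarefree. We do not prove this local agreement in general. (For related work on $GL_6$, see \cite{DS}.)

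The proof uses unitarity at almost all places at once. Suppose that there is a residue at a point $s>\frac12$ other than $1$, and that $\det t_v=1$. Then $t_v$ is bounded away from the tempered parameters. For $n=8$ we show that it also satisfies
$$
\tr\Sym^2(t_v^k)\ge0\qquad\text{for all }k\ge1.
$$
Although this is a statement about $E_8$, it needs only the spherical unitary duals of types $A$ and $D$. In the symplectic case it makes the symmetric square $L$ function a Dirichlet series with nonnegative coefficients and no singularity on the positive real axis, and Landau's theorem gives a contradiction. In the orthogonal case that $L$ function has a pole at $1$. There we combine the local inequality, or a substitute for it when $n=7$, with a mean value estimate coming from triality.

\section{Eisenstein series on $E_7$ and $E_8$ and their poles}

\subsection{Coordinates on the root system}\label{ss: coordinates}
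Let $I=\{0,\pm1,\pm2,\pm3\}$ if $n=7$, and $I=\{\pm1,\dots,\pm4\}$ if $n=8$. Give $\R^I$ the inner product $(e_i,e_j)=\delta_{ij}-\frac19$. For $J\subset I$ put $e_J=\sum_{j\in J}e_j$. The vectors
$$
e_i-e_j,\qquad \pm e_J\ \ (|J|=3),\qquad \pm e_J\ \ (|J|=6),\qquad \pm(e_I+e_i)\ \ (n=8\text{ only})
$$
form a root system $\Phi$ of type $E_n$. The \emph{level} of a root is one third of the sum of its coordinates.

Let $G$ be the split simply connected group with coroot system $\Phi$. Let $P=MN$ be the maximal parabolic subgroup for which the coroots of $N$ are those of positive level. Since $\Z\Phi=\{x\in\Z^I:3\mid\sum x_i\}$, we have
$$
M=\{(g,a)\in GL_n\times GL_1:\det g=a^3\},\qquad M^\vee=GL_n(\C)/\mu_3 .
$$
The roots of levels $1,2,3$ afford the representations $r_1=\wedge^3$, $r_2=\wedge^6$ and, if $n=8$, $r_3=\mathrm{std}\otimes\det$. A diagonal matrix in $GL_n(\C)$ determines a spherical representation of $G(F_v)$. We call the matrix \emph{$G$-unitary} if this representation is unitarizable.

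\subsection{$L$ functions of lower degree}\label{ss: lower}
We use the following facts about a unitary cuspidal representation $\pi$ of $GL_m(\A)$ and a unitary Hecke character $\eta$. Write $\|t\|$ for the largest absolute value of an eigenvalue of $t$.
\begin{enumerate}
\item $\|t_v\|\le q_v^{1/2-1/(m^2+1)}$ \cite{LRS}.
\item The sum $\sum_{v,k}k^{-1}|\tr t_v^k|^2q_v^{-k\sigma}$ converges for $\sigma>1$. Rankin--Selberg $L$ functions have no zeros in $\Re(s)>1$, and $L^S(s,\pi\times\wt\pi)$ has a simple pole at $1$ \cite{JS2}. The standard $L$ function has no zeros in $\Re(s)\ge1$ \cite{JS1}.
\item $L^S(s,\pi,\Sym^2\otimes\eta)$ is holomorphic off the lines $\Re(s)=0,1$ \cite{Tk}.
\item $L^S(s,\pi,\Sym^2\otimes\eta)$ and $L^S(s,\pi,\wedge^2\otimes\eta)$ have no zeros on $\Re(s)=1$ \cite{Sh2}.
\end{enumerate}
By (2), (3) and (4), $L^S(s,\pi,\wedge^2\otimes\eta)$ has no zeros in $\Re(s)\ge1$. If $\pi$ is self-dual, exactly one of $L^S(s,\pi,\Sym^2)$ and $L^S(s,\pi,\wedge^2)$ has a pole at $1$, and $\pi$ is called \emph{orthogonal} or \emph{symplectic} accordingly. In the symplectic case $m$ is even and the central character is trivial \cite{JS3}.

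\subsection{Normalization of the intertwining operator}
Let $V$ be the space of restrictions to $M(\A)$ of the forms in $\pi\boxtimes\chi$, and let $\Sigma\subset V$ be irreducible and globally generic. By definition $L(s,\pi,\wedge^3\otimes\chi)=L(s,\Sigma,r_1)$. The pairs $(\pi,\xi^3)$ and $(\pi\otimes\xi,1)$ give the same space $V$, and hence the same $L$ function.

Consider the Eisenstein series attached to the normalized induction of $\Sigma\otimes|a|^s$. Its constant term along $P$ is $f_s+M(s)f_s$, where
\begin{equation}\label{eq: M}
M(s)=\prod_j\frac{L(js,\Sigma,r_j)}{\ve(js,\Sigma,r_j)\,L(1+js,\Sigma,r_j)}\ \bigotimes_vN_v(s).
\end{equation}
For almost all $v$ the operator $N_v(s)$ preserves normalized spherical vectors. For all $v$ it is holomorphic and nonzero in $\Re(s)\ge\frac12$, by \cite[Theorem 4.11]{K4}. (Our cases are (xi) and (xiii) of \cite{La}, which are not among the exceptions in that theorem.)

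By Langlands' theory \cite[IV.3.11]{MW}, a pole of $M(s)$ at a real point $s_0>0$ is simple, and the corresponding residues of the Eisenstein series are square integrable. Moreover, the residue of $M(s)$ is a positive semidefinite Hermitian operator on the space induced from the $\Sigma$-isotypic cusp forms.

\begin{prop}\label{prop: pole}
Suppose that $L(s,\pi,\wedge^3\otimes\chi)$ has a pole at a real point $s_0\ge\frac12$, and has no pole at $s_0+1$.
\begin{enumerate}
\item The pole is simple, and $L(2s,\Sigma,r_2)$ is holomorphic at $s_0$.
\item There is a Hecke character $\xi$ such that $\xi^3=\chi$ and $\pi\otimes\xi$ is self-dual.
\item If $\pi$ is self-dual and $\chi=1$, then $q_v^{s_0/3}t_v$ is $G$-unitary for almost all $v$.
\end{enumerate}
\end{prop}

\begin{proof}
For $j\ge2$, $L(s,\Sigma,r_j)$ is a twisted standard or exterior square $L$ function of $\pi$ or $\wt\pi$. Local factors never vanish, so it has no zeros in $\Re(s)\ge1$. It has no poles in $\Re(s)\ge2$. Indeed, the Euler product converges there by \S\ref{ss: lower}(1), the exponents of each $\pi_v$ are less than $\frac12$, and tempered local factors are holomorphic in $\Re(s)>0$ \cite{HO}. By \eqref{eq: M}, the order of the pole of $M(s)$ at $s_0$ is therefore at least the sum of the orders of the poles of $L(s,\Sigma,r_1)$ and $L(2s,\Sigma,r_2)$. This gives (1).

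Let $R$ be the residue, and choose $f$ with values in $\Sigma$ such that $Rf\ne0$. By positivity $\langle Rf,f\rangle\neq0$. The Weyl group contains $-1$, so the element defining $M(s)$ acts on $M$ by $(g,a)\mapsto({}^tg^{-1},a^{-1})$, up to conjugation by $GL_n(F)$. Hence $Rf$ takes values in the restriction of $\wt\pi\boxtimes\chi^{-1}$, and this space is not orthogonal to $V$. Now $M$ is the kernel of the character $a^{-3}\det g$ of $GL_n\times GL_1$. Fourier expansion along the quotient gives a Hecke character $\eta$ with
$$
\wt\pi\cong\pi\otimes\eta,\qquad\chi^{-1}=\chi\eta^{-3}.
$$
The character $\xi=\eta^2\chi^{-1}$ satisfies $\xi^2=\eta$ and $\xi^3=\chi$. This gives (2).

The residue of the Eisenstein series of $f$ is a nonzero square integrable function. At almost every $v$ it is a Hecke eigenfunction with parameter $q_v^{-s_0/3}t_v$, which is therefore $G$-unitary. This parameter is conjugate to its inverse, and $t_v^{-1}$ is conjugate to $t_v$. This gives (3).
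\end{proof}

\section{Unitary Satake parameters}\label{s: local}

In this section we work over a $p$-adic field with residue field of order $q$.

\subsection{Known necessary conditions}
Write a Satake parameter as $uq^\nu$, with $u$ compact and $\nu$ real, and put $\Phi_u=\{\alpha\in\Phi:\alpha(u)=1\}$. By the reduction theorem of Barbasch and Moy \cite{BM1}, if $uq^\nu$ is unitary, then the projection of $\nu$ to each irreducible component of $\Phi_u$ is a unitary real parameter for the split group with that coroot system. Unitarity does not depend on the isogeny type of the group.

Let $S_l$ be the \emph{string} $\{\frac{l-1}2,\frac{l-3}2,\dots,-\frac{l-1}2\}$. A \emph{couple} of length $l$ and shift $\theta>0$ is the multiset $(S_l+\theta)\cup(S_l-\theta)$. The following are necessary conditions for the unitarity of a real parameter.

\smallskip
\noindent\emph{Type $A$} \cite{Ta}. The multiset of standard coordinates, normalized to have sum zero, is a disjoint union of strings $S_l$ and of couples with $\theta<\frac12$. In particular,
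\begin{equation}\label{eq: A}
\text{if }x\ge\tfrac12\text{ is a coordinate, then so is }x-1.
\end{equation}

\noindent\emph{Type $D$} \cite{BM2,Ba,MT}. The multiset $X$ of the standard coordinates and their negatives is a disjoint union of strings $S_l$ and couples, subject to these conditions.
\begin{enumerate}
\item[(D1)] If $l$ is even, then $S_l$ occurs an even number of times, and couples of length $l$ have $\theta<\frac12$.
\item[(D2)] If $l$ is odd, then couples of length $l$ have $\theta<1$. Their number is even unless $S_l$ occurs. If there are exactly two of them, their shifts have sum at most $1$.
\end{enumerate}

\subsection{The parameters to be studied}
For the rest of the section fix a real number $s>\frac12$ with $s\ne1$. Let $t$ be the Satake parameter of a self-dual, unitary, generic, unramified representation of $GL_n$, with $\det t=1$. \emph{We assume that $q^{s/3}t$ is $G$-unitary.}

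Index the eigenvalues by $I$ so that $t_{-i}=t_i^{-1}$, with $t_0=1$ if $n=7$. Write
$$
t_i=u_iq^{b_i},\qquad |u_i|=1,\qquad |b_i|<\tfrac12.
$$
Since the representation of $GL_n$ is unitary,
\begin{equation}\label{eq: Herm}
\text{for each }z,\text{ the multiset }\{b_i:u_i=z\}\text{ is stable under negation.}
\end{equation}
In particular $\tr t^k$ is real for all $k$. We have $q^{s/3}t=uq^\nu$, where
$$
\nu=s\lambda+b,\qquad (\lambda,e_i)=\tfrac13,\qquad b=\textstyle\sum_ib_ie_i .
$$
For $j>0$ we call $\{j,-j\}$ a \emph{pair}. Two pairs are in the same \emph{class} if $u_j=u_k^{\pm1}$. We are free to permute the pairs and to interchange $j$ with $-j$.

\subsection{Parameters close to the tempered ones}

\begin{lem}\label{lem: gap}
Put $\delta=\frac13\min(|s-1|,\,2s-1,\,1)$. Then $\|t\|\ge q^\delta$.
\end{lem}

\begin{proof}
We use four mutually orthogonal roots of $\Phi_u$. If $n=8$, they are $\gamma_j=e_I-e_j-e_{-j}$ for $1\le j\le 4$, and $\lambda$ is their sum. If $n=7$, they are $\gamma_0=e_I-e_0$ and $\alpha_j=e_0+e_j+e_{-j}$ for $1\le j\le3$, and $\lambda=\gamma_0+\frac12\sum\alpha_j$. In both cases they are orthogonal to $b$. Half their sum is not in $\Z^I$, so their span contains no further roots. They therefore form a Levi subsystem of type $4A_1$.

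Suppose that all $|b_i|<\delta$, and put $\nu_r=s\lambda+rb$ for $0\le r\le1$. By the choice of $\delta$, no root takes the value $\pm1$ on $\nu_r$. So the principal series for $\Phi_u$ with parameter $\nu_r$ is irreducible. It is also Hermitian. Indeed, the product of the four reflections negates $\lambda$ and fixes $b$, while by \eqref{eq: Herm} a permutation preserving $u$ negates $b$ and fixes $\lambda$. Since $\nu_1$ is unitary, so is $\nu_0$.

But the principal series at $\nu_0=s\lambda$ is irreducibly induced from a Hermitian principal series of the Levi subgroup of type $4A_1$, which must then be unitary. This is false, because one of the four roots takes the value $2s>1$.
\end{proof}

\subsection{Components of type $A$}
Call $\alpha\in\Phi_u$ a \emph{neighbor} of $\gamma\in\Phi_u$ if $(\alpha,\gamma)=1$. In a simply laced root system, the irreducible component containing $\gamma$ is generated by $\gamma$ and its neighbors. Let $J=\{\pm1,\pm2,\pm3\}$ and $\gamma=e_J\in\Phi_u$. The roots of $\Phi$ having inner product $1$ with $\gamma$ are the $e_{J'}$ with $J'\subset J$ and $|J'|=3$, together with the following, for $x\in J$:
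\begin{equation}\label{eq: neighbors}
\begin{aligned}
n=7:&\quad e_x-e_0,\quad e_I-e_x;\\
n=8:&\quad e_x-e_{\pm4},\quad e_I-e_x-e_{\pm4},\quad -(e_x+e_4+e_{-4}),\quad e_I+e_x.
\end{aligned}
\end{equation}

\begin{lem}\label{lem: A}
Suppose that none of $u_1,u_2,u_3$ equals $1$ and, if $n=8$, that none of them equals $u_4^{\pm1}$. Then $s<1$, and after relabeling the first three pairs,
$$
u_1,u_2\notin\R,\qquad u_1u_2=-1,\qquad u_3=-1,\qquad |b_3|=1-s.
$$
\end{lem}

\begin{proof}
None of the roots \eqref{eq: neighbors} lies in $\Phi_u$. So the neighbors of $\gamma$ correspond to the triples in $J$ over which the product of the $u_i$ is $1$. If there are none, the component of $\gamma$ has type $A_1$ and coordinates $(s,-s)$. This contradicts \eqref{eq: A}.

Such a triple cannot contain two indices with mutually inverse $u_i$, since the third $u_i$ would be $1$. We may therefore assume that $u_1u_2u_3=1$, and at most one of the three factors is $-1$.

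Suppose that none is $-1$. Then the only triples are $\{1,2,3\}$ and $\{-1,-2,-3\}$. Every index $i$ with $u_i\in\{u_1,u_2,u_3\}$ lies in $\{1,2,3\}$, so $b_1+b_2+b_3=0$ by \eqref{eq: Herm}. The component has type $A_2$ and coordinates $(s,0,-s)$. As $s\ne1$, this contradicts \eqref{eq: A}.

So we may take $u_3=-1$, and then $b_1+b_2=0$ for the same reason. There are four triples, $\{1,2,\pm3\}$ and $\{-1,-2,\pm3\}$. The component has type $A_3$, with simple roots
$$
e_1+e_2+e_{-3},\qquad e_3-e_{-3},\qquad e_{-1}+e_{-2}+e_{-3},
$$
and its coordinates are $(s,b_3,-b_3,-s)$. By \eqref{eq: A}, $|b_3|=|s-1|$. If $s>1$, the coordinates can only form the string $S_4$, which contradicts $|b_3|<\frac12$.
\end{proof}

\subsection{Components of type $D$}

\begin{lem}\label{lem: D}
Let $n=8$, suppose that $u_1,u_2\notin\R$, and put $c=|b_1|$.
\begin{enumerate}
\item If $u_1u_2=-1$, $u_3=-1$ and $u_4=1$, then $u_1=u_2$ and $c=|b_4|=1-s$.
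\item If $u_1=u_2$ and $u_3=u_4=1$, then $2c\le|b_3|+|b_4|$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\kappa=\frac12(e_1+e_2+e_{-1}+e_{-2})$. The seven vectors
\begin{gather*}
f_i=e_i+\kappa\quad(i=\pm3,\pm4),\qquad g=e_I-\kappa,\\
d=\tfrac12(e_1-e_2+e_{-1}-e_{-2}),\qquad d'=\tfrac12(e_1-e_2-e_{-1}+e_{-2})
\end{gather*}
are orthonormal. Their inner products with $\nu$ are $s+b_i$, $2s$, $0$ and $b_1-b_2$. If $u_1=u_2$, then $b_2=-b_1$.

Now go through the list of roots in \S\ref{ss: coordinates}. In case (2), $\Phi_u$ is the system $D_7$ on these seven vectors. In case (1), it is the sum of the system $A_3$ in the proof of lemma \ref{lem: A} and a system of type $D$. The latter is $D_4$ on $f_4,f_{-4},g,d$ if $u_1\ne u_2$, and it is $D_5$, with $d'$ added, if $u_1=u_2$. Up to sign, the coordinates of $\nu$ are thus
\begin{align*}
D_4:&\quad 2s,\ 0,\ s\pm\beta,\\
D_5:&\quad 2s,\ 0,\ s\pm\beta,\ 2c,\\
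D_7:&\quad 2s,\ 0,\ s\pm\beta,\ s\pm\beta',\ 2c.
\end{align*}
Here $\beta=|b_4|$ in case (1), and $\{\beta,\beta'\}=\{|b_3|,|b_4|\}$ in case (2), in whichever order is convenient. The multiset $X$ has $8$, $10$ or $14$ members. Decompose it so that (D1) and (D2) hold.

The member $2s>1$ occurs once, and all others are less than $s+\frac12$. So $2s$ is the top of a string or couple of some length $l\ge3$. In particular $2s-1\in X$. This gives $s<\frac32$, and so all members other than $2s$ are less than $2$. As $2s$ is not an integer, (D1) shows that it belongs to a couple, and $2s=\frac{l-1}2+\theta$.

If $s>1$, then $l$ is $5$ or $6$. For $l=6$, the member $\frac52-\theta$ lies strictly between $2$ and $2s$. For $l=5$, (D2) requires at least $15$ members. Both are impossible. Thus $s<1$, and $l$ is $3$ or $4$.

\emph{Suppose that $l=4$.} The positive members of the couple are $2s$, $3-2s$, $2s-1$ and $2-2s$. Since $3-2s>1$, we may assume that $3-2s=s+\beta$. Then $\beta=3-3s$, so $s>\frac56$ and $2-2s<s-\frac12$. This forces $2c=2-2s\le\beta$, which proves (2). In case (1) we would also need $2s-1=s-\beta=4s-3$, which is false.

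\emph{Suppose that $l=3$.} The positive members of the couple are $2s$, $2s-1$ and $2-2s$. By (D2), either $S_3$ or a second couple of length $3$ occurs as well. In case (1) this rules out $D_4$, and for $D_5$ there is room only for $S_3$. Then $s+\beta=1$, so $s-\beta=2s-1$ and $2c=2-2s$. This proves (1).

In case (2), suppose first that there is a second couple of length $3$, with shift $\theta'$. Then, as multisets,
$$
\{s\pm\beta,\ s\pm\beta',\ 2c\}=\{1+\theta',\ \theta',\ 1-\theta',\ 2s-1,\ 2-2s\}.
$$
We may assume that $s+\beta=1+\theta'$, so that $\beta>1-s$. The other four numbers split into two sets of two, each with sum $1$. The numbers $s\pm\beta'$ have sum $2s\neq1$, so $2c$ is matched with one of them. Hence $2c\le1-s+\beta'<\beta+\beta'$.

Suppose instead that $S_3$ occurs. We may assume that $s+\beta=1$, and then $s-\beta=2s-1$. After removing $S_3$ and our couple, we are left with five members $0,\pm x,\pm y$, where
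$$
\{x,\ y,\ 2-2s\}=\{s+\beta',\ s-\beta',\ 2c\}.
$$
We claim that $x+y\le1$. The five members cannot involve $S_5$, because $2\notin X$, nor $S_4$, by (D1). If they involve $S_3$, then (D1) and (D2) force the other two to be zero, and $x+y=1$. If they involve length $2$, then again $x+y=1$. If they involve only length $1$, the claim is part of (D2).

It follows that $\{x,y\}\ne\{s\pm\beta'\}$. So $2-2s$ is one of $s\pm\beta'$, whence $\beta'=|2-3s|$ and $\{x,y\}=\{4s-2,2c\}$. Finally
$$
2c\le3-4s=\beta+(2-3s)\le\beta+\beta'.\qedhere
$$
\end{proof}

\subsection{Key positivity property}
Put
$$
h(t)=\tr\Sym^2(t)=\tfrac12\big((\tr t)^2+\tr t^2\big).
$$

\begin{prop}\label{prop: pos8}
If $n=8$, then $h(t^k)\ge0$ for every $k\ge1$.
\end{prop}

\begin{proof}
Write $Y(x)=q^x+q^{-x}$. Let $m$ be the number of pairs with $u_j=1$.

\emph{The case $m\ge2$.} It is enough to show that $\tr t^{2k}\ge0$. A pair with $u_j=\pm1$ contributes at least $2$ to this trace, and a pair with $b_j=0$ contributes at least $-2$. So we are done unless some pair has $u_j\notin\R$ and $b_j\ne0$. By \eqref{eq: Herm} its class then contains a second pair, and we are in case (2) of lemma \ref{lem: D}. Since $Y$ is convex and increasing on $[0,\infty)$,
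$$
\tr t^{2k}\ge Y(2k|b_3|)+Y(2k|b_4|)-2Y(2kc)\ge0.
$$

\emph{The case $m=1$.} Take $u_4=1$. By lemma \ref{lem: A} and lemma \ref{lem: D}(1), the eigenvalues of $t$ are $\zeta q^{\pm(1-s)}$, where $\zeta$ runs over the fourth roots of unity. So every power of $t$ has nonnegative trace.

\emph{The case $m=0$.} No class consists of a single pair. For if the fourth pair were such a class, lemma \ref{lem: A} would give $u_3=-1$ and $u_1,u_2,u_4\notin\R$. The third pair would then be such a class too, and the lemma would give $-1\in\{u_1,u_2,u_4\}$. So there is either one class of four pairs, or there are two classes of two pairs.

Suppose that $u_1=\dots=u_4=z$. If $z=-1$, then $\tr t^{2k}>0$. If $z^3=1$, then $t$ is conjugate to $\diag(z,\bar z)\otimes t_+$, with $t_+$ positive and diagonal. In this case $h(t^k)>0$ if $3\mid k$, and $h(t^k)=\tr\wedge^2(t_+^k)>0$ otherwise. For any other $z$, the system $\Phi_u$ has only roots of even level. It has type $A_7$, with coordinates $\pm s+b_j$ for $1\le j\le4$, and the largest of these violates \eqref{eq: A}.

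Finally, suppose that $u_1=u_2=z'$ and $u_3=u_4=z$ lie in different classes. We may assume that $z\notin\R$. Four of the roots \eqref{eq: neighbors} lie in $\Phi_u$. With $\gamma$ they generate a system $A_3$ with coordinates $\pm s\pm b_3$, which violates \eqref{eq: A}. So $\gamma$ has another neighbor. This means, after inverting $z'$ if necessary, that $z(z')^2=1$. There are then exactly two further neighbors, and the component has type $A_4$, with simple roots
$$
e_4-e_3,\qquad e_1+e_2+e_3,\qquad e_{-1}+e_{-2}+e_{-4},\qquad e_{-3}-e_{-4}.
$$
Its coordinates are $\pm s\pm b_3$ and $0$, so \eqref{eq: A} gives $|b_3|=1-s$.

Since $(z')^2\ne1$, we may interchange the two classes. We get $|b_1|=1-s$ and $z^2=(z')^{\pm1}$. Hence $z^3=1$ or $z^5=1$, and the former would make the classes equal. So the eigenvalues of $t$ are $\zeta q^{\pm(1-s)}$, where $\zeta$ runs over the primitive fifth roots of unity. If $5\mid k$, then $h(t^k)>0$. Otherwise
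$$
2h(t^k)=Y(k(1-s))^2-Y(2k(1-s))=2.\qedhere
$$
\end{proof}

For $n=7$ a weaker inequality will be enough.

\begin{prop}\label{prop: pos7}
If $n=7$ and $q$ is large enough in terms of $s$, then
$$
\tr t^2\ge-|\det(1+t)|-4|\tr t|-13.
$$
\end{prop}

\begin{proof}
Put $z_j=t_j+t_j^{-1}+2$ for $1\le j\le3$. If some $u_j=1$, then $z_j\ge4$. Otherwise lemma \ref{lem: A} gives $z_j=2-q^{1-s}-q^{s-1}$ for some $j$. So for large $q$ we may assume that $z_1$ is real and $|z_1|\ge1$. Then $z_2+z_3$ is real, and
$$
z_1^2+z_2^2+z_3^2=z_1^2+(z_2+z_3)^2-2z_2z_3\ge-2|z_1z_2z_3|=-|\det(1+t)|.
$$
Now use $\tr t^2=z_1^2+z_2^2+z_3^2-4\tr t-13$.
\end{proof}

\section{Mean values of traces}

\subsection{An estimate from triality}\label{ss: triality}
In this subsection $\pi$ is orthogonal. Let $\omega$ be its central character, and let $K/F$ be the corresponding extension, of degree $1$ or $2$. Call an unramified place $v$ \emph{split} if $\det t_v=1$, and \emph{inert} otherwise. Put $t_v'=t_v$ if $n=8$, and $t_v'=\diag(t_v,1)$ if $n=7$. For a place $w$ of $K$ above $v$, let $t'_w$ be $t_v'$ if $v$ is split, and $(t'_v)^2$ if $v$ is inert. Then $t'_w$ is conjugate into $SO_8(\C)$. For $g\in SO_8(\C)$ define
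$$
T(g)=1+|\tr g|^2+|\det(1+g)|+|\det(1-g)|.
$$
The use of triality in the next proof follows Chenevier and Gan \cite{CG}.

\begin{lem}\label{lem: T}
The sum $\sum_wT(t'_w)q_w^{-\sigma}$ converges for $\sigma>1$.
\end{lem}

\begin{proof}
Let $\pi_K$ be the base change of $\pi$ \cite{AC}. By \S\ref{ss: lower}(2), only the two determinants need attention.

If $\pi_K$ is not cuspidal, then $n=8$ and $\pi_K=\pi_1\boxplus\pi_2$, with $\pi_i$ unitary cuspidal on $GL_4$. With $t_{i,w}$ denoting their Satake parameters,
$$
|\det(1\pm t'_w)|\le\sum_i|\det(1\pm t_{i,w})|^2\ll\sum_i\big(1+|\tr t_{i,w}|^2+|\tr\wedge^2t_{i,w}|^2\big).
$$
By \cite{K3}, $\wedge^2\pi_i$ is an isobaric sum of unitary cuspidal representations. So \S\ref{ss: lower}(2) applies.

Otherwise $\pi_K$ is cuspidal with trivial central character, and it is orthogonal by \S\ref{ss: lower}(4). By descent \cite{GRS,CKPS}, the $t'_w$ are, for almost all $w$, the Satake parameters of a globally generic cuspidal representation of split $SO_8$ over $K$. Pull this representation back to $Spin_8$, take a generic constituent, and apply either of the two pinned automorphisms of order three. Extend the result to a unitary, globally generic, cuspidal representation of $GSpin_8$ \cite[Chapter 4]{HS}. By \cite{AS}, its transfer $\Pi_\pm$ to $GL_8$ is an isobaric sum of unitary cuspidal representations.

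For almost all $w$, the Satake parameters of $\Pi_\pm$ are scalar multiples of the images of a lift of $t_w'$ under the two half-spin representations. Taking determinants shows that the scalars have absolute value $1$. So the half-spin traces $\chi_\pm$ satisfy $\sum_w|\chi_\pm(t'_w)|^2q_w^{-\sigma}<\infty$ for $\sigma>1$. Finally, $\det(1\pm g)=(\chi_+(g)\pm\chi_-(g))^2$.
\end{proof}

\begin{lem}\label{lem: norm}
For split $v$ we have $\|t_v\|^2\ll T(t'_v)+|\tr t_v^2|$, with an absolute implied constant. The sum $\sum_v\|t_v\|^4q_v^{-2\sigma}$, over all unramified $v$, converges for $\sigma>1$.
\end{lem}

\begin{proof}
Let $v$ be split. Write the eigenvalues of $t'_v$ as $x_j^{\pm1}$, put $y_j=x_j+x_j^{-1}$, and let
$$
Q(y)=\prod_{j=1}^4(y-y_j)=y^4-c_1y^3+c_2y^2-c_3y+c_4.
$$
Then $c_1=\tr t_v'$, $2c_2=c_1^2-\tr(t'_v)^2-8$, and $Q(\pm2)=\det(1\mp t'_v)$. So $c_1^2,c_2,c_3,c_4$ are all $O(T(t_v')+|\tr t_v^2|)$. The first assertion follows from the bound $|y_j|\ll\max_i|c_i|^{1/i}$.

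If $v$ is inert, the eigenvalues of $t'_v$ are $1,-1$ and $x_j^{\pm1}$ for $1\le j\le3$. Now
$$
\textstyle\sum y_j=\tr t'_v,\qquad\sum y_j^2=\tr(t'_v)^2+4,\qquad4\prod y_j^2=\det(1+t'_w).
$$
The same bound for roots gives $\|t_v\|^4\ll|\tr t_v|^4+|\tr t_v^2|^2+T(t_w')$, and here $q_w=q_v^2$.

The second assertion now follows from lemma \ref{lem: T} and \S\ref{ss: lower}(2), since the squares of a summable sequence are summable.
\end{proof}

\subsection{Application of Landau's theorem}
Recall Landau's theorem: a Dirichlet series with nonnegative coefficients is singular at the real point of its line of convergence.

\begin{thm}\label{thm: nonunitary}
Let $\pi$ be a self-dual cuspidal representation of $GL_n(\A)$, and let $s_0>\frac12$, $s_0\ne1$. Then there are infinitely many $v$ for which $q_v^{s_0/3}t_v$ is not $G$-unitary.
\end{thm}

\begin{proof}
Suppose not. After enlarging $S$, the results of section \ref{s: local} apply to every $v\notin S$ with $\det t_v=1$. In particular $\|t_v\|\ge q_v^\delta$ at these places, for a fixed $\delta>0$.

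Let $\pi$ be symplectic. Then $n=8$, and $\det t_v=1$ for all $v\notin S$. By proposition \ref{prop: pos8},
$$
L^S(s,\pi,\Sym^2)=\exp\Big(\sum_{v\notin S}\sum_{k\ge1}\frac{h(t_v^k)}{k\,q_v^{ks}}\Big)
$$
is a Dirichlet series with nonnegative coefficients. It is holomorphic at $s=1$ because $\pi$ is symplectic, and at every other positive real point by \S\ref{ss: lower}(3). So it converges for $\Re(s)>0$, and hence so does the expansion of each Euler factor. This gives $\|t_v\|\le1$, a contradiction.

Let $\pi$ be orthogonal, and use the notation of \S\ref{ss: triality}. By propositions \ref{prop: pos8} and \ref{prop: pos7}, there is a constant $C>0$ such that $\tr t_v^2\ge-C\,T(t_v')$ for all split $v\notin S$. For these $v$ put $A_v=2h(t_v)+(2C+1)T(t'_v)$. By lemma \ref{lem: norm},
\begin{equation}\label{eq: Av}
A_v\ge|\tr t_v^2|+T(t'_v)\gg\|t_v\|^2\ge q_v^{2\delta}.
\end{equation}
The function
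$$
D(s)=L^S(s,\pi,\Sym^2)\,L^S(s,\pi,\Sym^2\otimes\omega)
$$
is holomorphic in $\Re(s)>1$. In its logarithm, the terms with $k=1$ add up to $\sum_{v\text{ split}}2h(t_v)q_v^{-s}$. For fixed $\sigma=\Re(s)>1$ we have $\|t_v\|^2q_v^{-\sigma}\le2^{1-\sigma}<1$, so the terms with $k\ge2$ at $v$ add up to $O(\|t_v\|^4q_v^{-2\sigma})$. By lemmas \ref{lem: T} and \ref{lem: norm},
$$
\exp\Big(\sum_{v\text{ split}}A_vq_v^{-s}\Big)=D(s)\,e^{H(s)},
$$
where $H$ is holomorphic in $\Re(s)>1$. The left side has nonnegative coefficients, so it converges for $\Re(s)>1$. Hence $\sum_{v\text{ split}}A_vq_v^{-1-\delta}<\infty$. As the split places have positive density, this contradicts \eqref{eq: Av}.
\end{proof}

\section{The root number}

Let $\phi_v$ be the Langlands parameter of $\pi_v$, and let $\psi$ be a nontrivial character of $F\backslash\A$. Consider the equality of Shahidi's local root number with the Artin root number,
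\begin{equation}\label{eq: local eps}
\ve(\tfrac12,\pi_v,\wedge^3,\psi_v)=\ve(\tfrac12,\wedge^3\phi_v,\psi_v).
\end{equation}
By \cite[Theorem 3.5 and \S7]{Sh1} it holds if $v$ is archimedean and, by multiplicativity, if $\pi_v$ is a subquotient of a principal series.

\begin{prop}\label{prop: root}
If $\pi$ is orthogonal and \eqref{eq: local eps} holds for all $v$, then $\ve(\frac12,\pi,\wedge^3)=1$.
\end{prop}

\begin{proof}
Each $\phi_v$ is orthogonal by \cite[Theorem 1.4.2]{Ar}. For an orthogonal parameter $\phi$, Deligne's formula \cite{De} (see \cite{Sc} for Weil--Deligne parameters) reads
$$
\ve(\tfrac12,\phi,\psi_v)=w_2(\phi)\,\ve(\tfrac12,\det\phi,\psi_v),
$$
where the Stiefel--Whitney class $w_2(\phi)$ is viewed as a sign. Quadratic Hecke characters have root number $1$, and so does $\pi$, by Lapid's theorem \cite{Lp}. Hence $\prod_vw_2(\phi_v)=1$.

The group $H^2(BO_n,\Z/2)$ is spanned by $w_2$ and $w_1^2$, and the sign attached to $w_1(\phi_v)^2$ is $\omega_v(-1)$. So $w_2(\wedge^3\phi_v)=w_2(\phi_v)^a\,\omega_v(-1)^b$, with $a$ and $b$ independent of $v$. Also $\det\wedge^3\phi_v$ is a fixed power of $\omega_v$. Apply Deligne's formula to $\wedge^3\phi_v$ and multiply over $v$.
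\end{proof}

\begin{rmk}
This proposition is our only use of \cite{Ar}, whose results depend on the twisted weighted fundamental lemma. It enters only in the last sentence of theorem \ref{thm: main}.
\end{rmk}

\section{Application to poles of the exterior cube $L$ function}

\begin{thm}\label{thm: main}
Let $F$ be a number field, let $n$ be $7$ or $8$, let $\pi$ be a unitary cuspidal representation of $GL_n(\A)$, and let $\chi$ be a unitary Hecke character.
\begin{enumerate}
\item The completed function $L(s,\pi,\wedge^3\otimes\chi)$ is entire unless there are $\tau\in\R$ and a Hecke character $\xi$ such that $\xi^3=\chi|\cdot|^{i\tau}$ and $\pi\otimes\xi$ is self-dual. In that case it equals $L(s-i\tau,\pi\otimes\xi,\wedge^3)$.
\item If $\pi$ is self-dual, then $L(s,\pi,\wedge^3)$ is holomorphic on $\C$ apart from at most simple poles at $0$, $\frac12$ and $1$.
\item In (2), there is no pole at $\frac12$ if $\pi$ is symplectic, or if $\ve(\frac12,\pi,\wedge^3)=1$. In particular there is none if \eqref{eq: local eps} holds at the ramified places, for example if every $\pi_v$ is a subquotient of a principal series.
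\end{enumerate}
\end{thm}

\begin{proof}
By \eqref{eq: FE} it suffices to consider poles in $\Re(s)\ge\frac12$. The $L$ function is holomorphic for large $\Re(s)$. So, given such a pole $\rho$, there is a largest integer $m\ge0$ for which $\rho+m$ is a pole. Write $\rho+m=s_0+i\tau$. Proposition \ref{prop: pole} applies to $(\pi,\chi|\cdot|^{i\tau})$ at $s_0$, and its second part gives (1).

Now let $\pi$ be self-dual and $\chi=1$. Since $\pi$ and $\pi\otimes\xi$ are both self-dual, their central characters show that $\xi^{2n}=1$. Thus $\tau=0$. By proposition \ref{prop: pole}(3) and theorem \ref{thm: nonunitary}, $s_0$ is $\frac12$ or $1$. Hence $m=0$ and $\rho=s_0$. The pole is simple by proposition \ref{prop: pole}(1). This proves (2).

If $\pi$ is symplectic, then $L^S(s,\Sigma,r_2)=L^S(s,\pi,\wedge^2)$, so $L(2s,\Sigma,r_2)$ has a pole at $\frac12$. By proposition \ref{prop: pole}(1), $L(s,\pi,\wedge^3)$ has none. If the root number is $1$, then \eqref{eq: FE} shows that the order at $\frac12$ is even. It is at least $-1$, so it is nonnegative. The last assertion follows from proposition \ref{prop: root}.
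\end{proof}

\begin{rmk}
Local factors have no zeros, so the holomorphy assertions also hold for every partial $L$ function. Part (1) is the argument of \cite{K1,KS1}, and is included for completeness.
\end{rmk}

\begin{rmk}
The parameter with eigenvalues $\zeta q^{\pm(1-s)}$, $\zeta^4=1$, which appeared in the proof of proposition \ref{prop: pos8}, satisfies $\tr t=\tr t^2=\tr t^3=0$. It is therefore invisible in the coefficients at primes of the standard, Rankin--Selberg, square and exterior cube $L$ functions. This is why the symplectic case requires positivity for all powers of $t$.
\end{rmk}

\end{document}
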